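\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{rem}[thm]{Remark}
\newcommand\R{{\mathbb R}}
\newcommand\e{\varepsilon}
\newcommand\G{\Gamma}
\newcommand\Om{\Omega}
\newcommand\FF{{\mathcal F}}
\newcommand\EE{{\mathcal E}}
\newcommand\LL{{\mathcal L}}
\newcommand\KK{{\mathcal K}}
\newcommand\nn{{\mathbf n}}
\newcommand\av[1]{\langle #1\rangle}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\dv}{div}

\begin{document}
\title[Generation of interfaces for the Cahn-Hilliard equation]
{Global stability of fronts and generation of interfaces for the
generalized Cahn-Hilliard Equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the sharp interface limit of Cahn-Hilliard equations with
forcing terms for initial data that are not well prepared. We first
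prove that the planar front is globally asymptotically stable, on the
line and on cylinders of dimension two and three: every bounded
integrable perturbation, whatever its size and its energy, converges to
a translate of the front. We deduce that the equation generates
interfaces. The initial layer, of width $\e$, may have any shape in the
normal direction and any periodic structure along the interface. After a
time of order $\e^3$ its excess energy is arbitrarily small, and from
then on the solution follows the forced Mullins-Sekerka flow as long as
that flow is smooth. This applies in particular to the datum equal to
$+1$ on one side of a surface and to $-1$ on the other.
\end{abstract}
\maketitle
\textbf{Keywords:} {\small Cahn-Hilliard equation, forcing, generation of
interfaces, stability of fronts, sharp interface limit.}

\section{Introduction}

In this paper we show that solutions of the Cahn-Hilliard equation create
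by themselves the transition profile which the theory of the sharp
interface limit usually requires of the initial data. The result rests on
a global stability theorem for the planar front. We describe that problem
first, and then turn to the equation with forcing terms considered by
Antonopoulou, Karali and Orlandi in \cite{AKO}.

\subsection{The Cahn-Hilliard Equation and its fronts}
Let $W(m)=\frac14(m^2-1)^2$ and $f=W'$. In the fast variables $(x,\tau)$
the equation reads
\begin{equation}\label{ch}
\partial_\tau m=\Delta\mu(m),\qquad \mu(m):=-\Delta m+f(m).
\end{equation}
It decreases the free energy $\FF(m)=\int\frac12|\nabla m|^2+W(m)$. The
phases $\pm1$ are joined by the stationary front
$\bar m(z)=\tanh(z/\sqrt2)$, whose energy per unit area is
$\sigma=2\sqrt2/3$.

For the second order equation $\partial_\tau m=-\mu(m)$ on the line, Fife
and McLeod \cite{FM} proved by comparison arguments that all front-like
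data converge to a front. Equation \eqref{ch} has no comparison principle
and its linearization has no spectral gap. Stability under small
perturbations was established by Bricmont, Kupiainen and Taskinen
\cite{BKT}, by Carlen, Carvalho and Orlandi \cite{CCO1} and by Howard
\cite{Ho}; see \cite{KKT} for the whole space and \cite{DGS} for strips.
For large perturbations on the line, Otto and Westdickenberg \cite{OW},
and Otto, Scholtes and Westdickenberg \cite{OSW}, obtained optimal
relaxation rates in $H^{-1}$ and $L^1$ settings under the condition
$\FF<3\sigma$. This condition forbids an additional pair of fronts. Such a
pair lives for a time which is exponential in its width \cite{BX}, and the
mass diffusing in from infinity can make it wider.

We prove that no condition on the energy is needed. Fronts which survive
forever must separate at least at the rate $\log\tau$. On the other hand we
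show that, for integrable perturbations, no front travels farther than
$o(\log\tau)$. Hence only one survives.

\subsection{The $\e$-dependent generalized Cahn-Hilliard Equation}
In the slow variables $\xi=\e x$, $t=\e^3\tau$, with a mass supply $G_1$
and an external field $G_2$, the equation becomes
\begin{equation}\label{gch}
\partial_tm^\e=\Delta\mu^\e+G_1,\qquad
\mu^\e=-\e\Delta m^\e+\frac1\e f(m^\e)-G_2 .
\end{equation}
Its limit as $\e\to0$ is a moving boundary problem for an interface
$\G_t$, with mean curvature $K$ and normal velocity $V$:
\begin{equation}\label{ms}
\Delta\bar\mu=-G_1\ \ \text{off }\G_t,\qquad
\bar\mu=\frac\sigma2K-G_2,\quad V=\frac12[\partial_\nu\bar\mu]
\ \ \text{on }\G_t .
\end{equation}
Without forcing this is the Mullins-Sekerka flow. It was derived formally
by Pego \cite{Pego} and rigorously by Alikakos, Bates and Chen \cite{ABC}.
Carlen, Carvalho and Orlandi \cite{CCO} computed its corrections by a
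Hilbert expansion, and the forced problem was treated in \cite{AKO}.

The problem is posed in \cite{CCO,AKO} for data which are $-1$ on one side
of an interface $\G_0$ and $+1$ on the other. The convergence theorems of
\cite{ABC,AKO}, however, concern solutions which start from a high order
approximate solution. The variational approach of Le \cite{Le} requires
the initial energy to converge to $\sigma|\G_0|$. Under a mere bound on
the energy, Chen \cite{C2} obtains a varifold solution, which may carry
interfaces that are invisible in the limit of $m^\e$. For the Allen-Cahn
equation the corresponding gap is closed by the generation theorems of de
Mottoni and Schatzman \cite{dMS} and of Chen \cite{C1}, which use the
maximum principle. We do not know of an earlier generation theorem for the
Cahn-Hilliard equation.

We prove one here, for initial layers of width $\e$ which need not be
close to $\bar m$, need not be monotone and need not have finite energy.
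We then deduce convergence to \eqref{ms}. As in \cite{AKO}, we assume that
\eqref{ms} has a smooth solution; see \cite{ES} for local existence in the
unforced case.

\section{Notations and Main results}

\subsection{Cylinders, interfaces and initial layers}
Let $n\le3$. For a lattice $\LL$ of full rank in $\R^{n-1}$ we set
$Z=(\R^{n-1}/\LL)\times\R$, with coordinates $x=(y,z)$. If $n=1$ then
$Z=\R$. The mean over the cross section is denoted by $\av{\cdot}$.
Integrals over $Z$, including $\FF$, are taken per unit cross section.

We consider \eqref{gch} on the torus $\Om=\R^n/\mathbb Z^n$,
$n\in\{2,3\}$, with $G_1,G_2\in C^\infty(\Om)$, and we set
\[
\FF_\e(m)=\int_\Om\frac\e2|\nabla m|^2+\frac1\e W(m)\,{\rm d}\xi .
\]
An interface is a smooth closed embedded hypersurface $\G\ne\emptyset$
which separates $\Om$ into two open sets $\Om^\pm$. Its area is $|\G|$ and
its signed distance $d$ is positive in $\Om^+$. On $\G$ we put
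$\nu=\nabla d$, $K=-\Delta d$ and $V=\partial_td$. Jumps are taken as the
value in $\Om^+$ minus the value in $\Om^-$. A smooth solution of
\eqref{ms} on $[0,T]$ is a smooth family of interfaces $\G_t$, together
with a continuous $\bar\mu$ which is smooth up to $\G_t$ from both sides.
We write $\bar\chi(t)=\sgn d(\cdot,\G_t)$. Then
$\partial_t\bar\chi=\Delta\bar\mu+G_1$ in the sense of distributions.

\medskip\noindent
{\bf A1: Assumptions on the initial data.} Fix a bounded, nonincreasing,
integrable function $\Psi:[0,\infty)\to[0,\infty)$ and a compact set
$\mathfrak L$ of lattices of full rank in $\R^{n-1}$. The data
$m_0^\e=m_*^\e+r^\e$ are bounded in $L^\infty(\Om)$ uniformly in $\e$, and:
\begin{itemize}
\item[(a)] $|m_*^\e-\bar\chi(0)|\le\Psi\big(|d(\cdot,\G_0)|/\e\big)$ and
$\|r^\e\|_{L^2(\Om)}^2=o(\e)$;
\item[(b)] for almost every $\xi\in\G_0$, each weak$^*$ limit point of
$x\mapsto m_*^\e(\xi+\e x)$ as $\e\to0$ is periodic under a lattice in the
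tangent plane at $\xi$ which is isometric to an element of $\mathfrak L$.
\end{itemize}

\begin{rem}
Assumption A1 holds for $m_0^\e=\bar\chi(0)$. It holds for $U(d/\e)$
whenever $|U-\sgn|\le\Psi(|\cdot|)$, however often $U$ changes sign. For a
curve with arc length $s$ it holds for $U(s/\e,d/\e)$ with $U$ periodic in
the first variable and subject to the same bound. This includes zigzag
interfaces and interfaces lined with rows of droplets of size $\e$.
\end{rem}

\noindent{\bf Notational convention.} The norm $\|\cdot\|$ is that of
$L^2$. Constants $C,c>0$ may change from line to line. They never depend
on $\e$. Bounded data give a unique global solution of \eqref{ch} or
\eqref{gch} in the settings below, smooth for positive times; see
Appendix A.1.

\subsection{Main results}

\begin{thm}\label{front}
Let $n\le3$, let $m_0-\sgn z\in L^1(Z)\cap L^\infty(Z)$, and let $m$ solve
\eqref{ch} on $Z$ with datum $m_0$. Define $z_*$ by
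$\int_Z(m_0-\sgn(z-z_*))=0$. Then
\[
\lim_{\tau\to\infty}\|m(\tau)-\bar m(z-z_*)\|_{H^1(Z)}=0,\qquad
0\le\FF(m(\tau))-\sigma\le C\tau^{-1/2}\quad(\tau\ge1),
\]
where $C$ depends on $m_0$ and $\LL$.
\end{thm}

\begin{thm}\label{gen}
For every $\eta>0$ there is $\tau_\eta$, depending only on $\eta$, $\Psi$
and $\mathfrak L$, with the following property. If $m^\e$ solves
\eqref{gch} with data as in A1, then for each fixed $\tau\ge\tau_\eta$
\[
\limsup_{\e\to0}\FF_\e(m^\e(\e^3\tau))\le(\sigma+\eta)|\G_0|,\qquad
\|m^\e(\e^3\tau)-\bar\chi(0)\|=O(\sqrt\e).
\]
\end{thm}

\begin{thm}\label{limit}
Let $\G_t$, $t\in[0,T]$, be a smooth solution of \eqref{ms}, and let
$m^\e$ solve \eqref{gch} with data as in A1. If $t_\e\le T$ and
$t_\e/\e^3\to\infty$, then
\begin{equation}\label{conv}
\lim_{\e\to0}\ \sup_{t_\e\le t\le T}\Big(\|m^\e(t)-\bar\chi(t)\|
+\big|\FF_\e(m^\e(t))-\sigma|\G_t|\big|\Big)=0 .
\end{equation}
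\end{thm}

\begin{rem}
Some restriction on the width of the layer is needed. Flat fronts at
distance $h$ move exponentially slowly in $h/\e$, see \cite{BX}, so a layer
much wider than $\e|\log\e|$ can keep its excess energy. We do not know
whether condition (b) can be dropped. We obtain no rate in \eqref{conv},
and we treat only the torus.
\end{rem}

Theorem \ref{front} is proved in Section 3. The use of the energy, the
dissipation and an $H^{-1}$ distance comes from \cite{OW}. Inequality (ii)
of Lemma \ref{static} is in the spirit of Otto and Reznikoff \cite{OR},
and bounding the length of an orbit by means of such an inequality goes
back to {\L}ojasiewicz and Simon \cite{Si}. The new point is that all the
fronts are enclosed in a box, on which the chemical potential is small
whatever their number. The box then acts on the far field as a Dirichlet
boundary. Theorem \ref{gen} is proved in Section 4. Section 5 contains the
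propagation step, for which we adapt known relative energy methods.

\section{The relaxation to the planar front}

In this section $m$ is as in Theorem \ref{front}, the symbol $o(\cdot)$
refers to $\tau\to\infty$, and $D(u):=\|\nabla\mu(u)\|^2$. The main step is
the following result.

\begin{thm}\label{disp}
For large $\tau$ the function $\av m$ has a fixed odd number $k$ of zeros
$z_1<\dots<z_k$, and $R(\tau):=\max_i|z_i(\tau)|=o(\log\tau)$.
\end{thm}

\subsection{Decomposition into fronts}

\begin{lem}\label{dec}
There are $\tau_0\ge2$ and an odd $k$ such that for $\tau\ge\tau_0$ the
function $\av m$ has exactly $k$ zeros $z_1<\dots<z_k$. Let $Z_i$ be the
part of $Z$ on which $z_i$ is the zero nearest to $z$. Then
\begin{equation}\label{near}
z_{i+1}-z_i\to\infty,\qquad
\|m-(-1)^{i-1}\bar m(z-z_i)\|_{C^1(Z_i)}\to0 .
\end{equation}
Moreover, for $\tau\ge\tau_1\ge\tau_0$,
\begin{equation}\label{move}
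|z_i(\tau)-z_i(\tau_1)|\le1+C\int_{\tau_1}^\tau
\|\nabla\mu(m)\|_{L^2(|z-z_i|<2)}\,{\rm d}\tau' .
\end{equation}
\end{lem}

\begin{proof}
We have $\frac{\rm d}{{\rm d}\tau}\FF(m)=-D(m)$, so $D(m)$ is integrable
on $(1,\infty)$. Since $f'\ge-1$ and
$\|m_\tau\|^2\le\|\nabla m_\tau\|\sqrt{D(m)}$,
\begin{equation}\label{dD}
\frac{\rm d}{{\rm d}\tau}D(m)
=-2\int\big(|\nabla m_\tau|^2+f'(m)m_\tau^2\big)\le\frac12D(m).
\end{equation}
Therefore $D(m)\to0$. The identity
$\|\mu\|^2=\int(\nabla\mu\cdot\nabla m+\mu f(m))$ shows that $\|\mu(m)\|$
is bounded. All derivatives of $m$ are bounded for $\tau\ge1$. Hence every
local limit $U$ of translates of $m(\tau)$, as $\tau\to\infty$, is a
bounded solution of $\Delta U=f(U)$ on $Z$ with finite energy.

The quantity $\av{\frac12U_z^2-\frac12|\nabla_yU|^2-W(U)}$ is constant in
$z$ and integrable, so it vanishes. By Modica's inequality \cite{Mo}, a
bounded entire solution satisfies $\frac12|\nabla U|^2\le W(U)$. Thus
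\[
\av{|\nabla_yU|^2}=\av{\tfrac12|\nabla U|^2-W(U)}\le0 .
\]
So $U=U(z)$ and $U_z^2=2W(U)$, which means that $U=\pm1$ or that $U$ is a
translate of $\pm\bar m$.

It follows that for large $\tau$ the zeros of $\av m$ are simple, that
their distances diverge, and that each carries energy $\sigma-o(1)$. They
are finite in number. Since $m-\bar m$ is continuous in $\tau$ with values
in $H^2$, this number is constant and odd. The same compactness gives
\eqref{near}.

Let $\theta\ge0$, $\theta\not\equiv0$, be even, smooth and supported in
$(-1,1)$. The equation $\int\av m\,\theta(z-\zeta_i)\,{\rm d}z=0$ defines a
smooth $\zeta_i=z_i+o(1)$, because $\int\bar m\,\theta'\ne0$.
Differentiating it and using $\av m_\tau=\av{\mu(m)}_{zz}$ we get
\eqref{move}.
\end{proof}

\subsection{Estimates at a fixed time}
Let $u=u(\tau)$ be smooth functions of bounded energy with
$u-\bar m\in H^3(Z)$. Suppose that $u$ satisfies \eqref{near} and that
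$\av u$ vanishes exactly at $z_1,\dots,z_k$. Let $\rho\ge4R$ with
$\rho\to\infty$. We write
\begin{equation}\label{not}
\begin{gathered}
M=\av u,\qquad g=-M''+f(M),\qquad\lambda=\av{\mu(u)},\qquad D=D(u),\\
v=M-\sgn z,\qquad Q=\int_{|z|>\rho}v^2 .
\end{gathered}
\end{equation}

\begin{lem}\label{static}
For large $\tau$ the following estimates hold.
\begin{itemize}
\item[(i)] $\|u-M\|_{H^1}^2+\|g-\lambda\|_{H^1}^2+|\FF(u)-\FF(M)|\le CD$.
\item[(ii)] $\FF(M)\le k\sigma+C\|g\|^2$.
\item[(iii)] $|g|+|\lambda|\le C\sqrt{\rho D}$ for $|z|\le\rho$.
\item[(iv)] $\|\nabla u\|^2_{H^1(|z|>\rho/2)}\le C(D+e^{-\rho/6})$.
\item[(v)] $\int_{|z|>\rho}\lambda v\ge\frac12Q-C(D+e^{-\rho/6})$ and
$\|g\|^2\le C(Q+\rho^2D+e^{-\rho/6})$.
\end{itemize}
\end{lem}

\begin{proof}
(i) The function $w=u-M$ has mean zero on each cross section and tends to
zero uniformly. Testing $\mu(u)$ with $w$ gives
\[
\int|\nabla_yw|^2+w_z^2+(f'(M)+o(1))w^2=\int(\mu(u)-\lambda)w .
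\]
The operator $-\partial_z^2+f'(\bar m)$ is nonnegative, since it
annihilates $\bar m'>0$. By \eqref{near} and a partition of unity with
gradient $o(1)$, we get $-\partial_z^2+f'(M)\ge-o(1)$. The Poincar\'e
inequality on the cross section, applied to $w$ and to $\mu(u)-\lambda$,
now yields $\|w\|_{H^1}^2\le CD$. The other two bounds follow, because
$\lambda-g=3M\av{w^2}+\av{w^3}$ and because the terms linear in $w$ drop
out of $\FF(u)-\FF(M)$. In particular $\|g'\|^2\le CD$.

(ii) Let $c_i$ be a maximum point of $|M|$ on $[z_i,z_{i+1}]$, and put
$c_0=-\infty$, $c_k=\infty$. Then $M'(c_i)=0$ and $|M(c_i)|\to1$. Fix
$I=(c_{i-1},c_i)$. After a change of sign of $M$ and $g$, the function $M$
is $C^1$ close to $\bar m(z-z_i)$ on $I$. Set
\[
b(M)=\frac{1-M^2}{\sqrt2},\qquad p=M'-b(M),\qquad
\beta=b(M(c_{i-1}))^2+b(M(c_i))^2 .
\]
Then $p=o(1)$ uniformly on $I$. We have $W=b^2/2$,
$\int_{-1}^1b=\sigma$, and $\int_M^1b=(1+o(1))\,b(M)^2/(2\sqrt2)$ as
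$M\to1$. Therefore
\begin{equation}\label{bog}
\int_I\frac12M'^2+W(M)=\sigma+\frac12\int_Ip^2
-\frac{1+o(1)}{2\sqrt2}\,\beta .
\end{equation}
The function $p$ solves $p'=\sqrt2Mp-g$. With $\varphi=3M-2M^3$ one
computes
\[
(p^2\varphi)'=p^2\Big(\frac{3+3M^2-2M^4}{\sqrt2}+(3-6M^2)p\Big)
-2pg\varphi .
\]
The factor in brackets is at least $3/\sqrt2-o(1)$, and the integral of
the left side over $I$ is $(1+o(1))\beta$. Since $3/\sqrt2>2$, Young's
inequality gives $\int_Ip^2\le\beta/2+C\int_Ig^2$. We insert this in
\eqref{bog}, use $1/4<1/(2\sqrt2)$, and sum over $i$.

(iii) Since $\int gM'=0$, an integration by parts gives, for every $z$,
\[
2g(z)=\int g'\,\big(M-\sgn(\cdot-z)\big).
\]
For $|z|\le\rho$ we have $\|M-\sgn(\cdot-z)\|^2\le C\rho$, because
$v^2\le CW(M)$ outside $[-\rho,\rho]$. Now use (i).

(iv) A first derivative $w=\partial u$ solves
$-\Delta w+f'(u)w=\partial\mu(u)$, and $f'(u)\ge1$ for $|z|\ge\rho/3$.
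The function
$\varphi=\big(e^{-(\rho/2-|z|)_+/2}-e^{-\rho/12}\big)_+$ vanishes for
$|z|\le\rho/3$ and satisfies $\varphi'^2\le\frac12(\varphi^2+e^{-\rho/6})$.
The claim follows from
\[
\int|\nabla(\varphi w)|^2+f'(u)\varphi^2w^2
=\int\varphi^2w\,\partial\mu(u)+\varphi'^2w^2 .
\]

(v) For $|z|>\rho$ we have $g=c(z)v-M''$ with $1\le c(z)\le3$. We combine
this with (i) and (iv), and use (iii) for $|z|\le\rho$.
\end{proof}

\subsection{Proof of Theorem \ref{disp}}
We proceed in three steps.

\medskip\noindent{\bf Step 1: the box and the far field.}
Since $D(m)$ is integrable, \eqref{move} gives $R=o(\sqrt\tau)$. Define
\begin{equation}\label{rho}
\rho(\tau)=\sup_{\tau'\ge\tau_0}\big(4R(\tau')+18\log\tau'\big)
\min\big\{1,\sqrt{\tau/\tau'}\big\}.
\end{equation}
Then $\rho$ is nondecreasing and $\rho/\sqrt\tau$ decreases to zero, so
$0\le\dot\rho\le\rho/(2\tau)$. Also $\rho\ge4R$ and
$e^{-\rho/6}\le\tau^{-3}$.

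Let $a$ solve $a_\tau=2a_{zz}$ on each of the half lines $\pm z>0$, with
$a(0,\tau)=0$ and $a(\cdot,0)=\av{m_0}-\sgn z$. The datum is integrable, so
$\|a(\tau)\|_{L^1}\to0$ and, on each half line,
\begin{equation}\label{heat}
\|\partial_z^la\|_{L^p}=o\big(\tau^{-(l+1-1/p)/2}\big),\qquad
l\ge0,\quad1\le p\le\infty .
\end{equation}
The boundary flux
\[
J_0:=|a_z(0^+)|+|a_z(0^-)|
\le C\tau^{-3/2}\int|z|e^{-z^2/8\tau}|a(z,0)|\,{\rm d}z
\]
is integrable in $\tau$, by Fubini's theorem. Put
$J=J_0+\rho\tau^{-3/2}$. For large $\tau$, \eqref{heat} gives
\begin{equation}\label{J}
J\le C/\tau,\qquad|\partial_z^la|\le CJ\rho^{1-l}\quad
\text{for }0<|z|\le\rho,\ 0\le l\le3 .
\end{equation}

Let $\omega$ be smooth, equal to $0$ on $[-\frac12,\frac12]$ and to $1$
outside $(-1,1)$. We remove the far field by setting
\[
\hat a=\omega(z/\rho)\,a,\qquad u=m-\hat a .
\]
Lemma \ref{static} applies to $u$, and from now on we use the notation
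\eqref{not}. The function $u$ solves
\[
u_\tau=\Delta(\mu(u)+P)+q,
\]
where
\[
P=\mu(m)-\mu(u)-2\hat a=3(u^2-1)\hat a+3u\hat a^2+\hat a^3-\hat a_{zz},
\qquad q=2\hat a_{zz}-\hat a_\tau .
\]
The function $q$ is supported in $|z|\le\rho$, and $|q|\le CJ/\rho$ because
$\dot\rho\le1/\rho$. The norm $\|u^2-1\|$ is bounded. So \eqref{heat},
\eqref{J} and Lemma \ref{static}(iv) yield
\begin{equation}\label{P}
\begin{gathered}
\|q\|_{L^1}\le CJ,\qquad\|P\|=o(\tau^{-1/2}),\qquad
|P|\le C\rho J\ \text{ at }|z|=\rho,\\
\|\nabla P\|\le o(1)\sqrt D+CJ+o(1/\tau).
\end{gathered}
\end{equation}

\medskip\noindent{\bf Step 2: differential inequalities.}
Below, $\mathsf e$ denotes a positive function of the form
$C\tau\rho J^2+o(1/\tau)$. Let $\EE=\FF(u)-k\sigma$. By \eqref{P} and Lemma
\ref{static}(iii),
\begin{equation}\label{dE}
\dot\EE=-D-\int\nabla\mu(u)\cdot\nabla P+\int\lambda q
\le-\frac12D+\frac{\mathsf e}\tau .
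\end{equation}
By \eqref{near} we have $\liminf\EE\ge0$. Together with \eqref{dE} and
Lemma \ref{static}(i), (ii), (v), this gives
\begin{equation}\label{two}
-\int_\tau^\infty\frac{\mathsf e}{\tau'}\,{\rm d}\tau'
\le\EE(\tau)\le C(Q+\rho^2D+\tau^{-3}).
\end{equation}

For $z\ne0$ define
\[
\Phi(z,\tau)=\int_0^\tau\big(\av{\mu(m)}_z-2a_z\big)\,{\rm d}\tau',\qquad
H=\frac12\int_{|z|>\rho}\Phi^2 .
\]
The $L^2$ norm of the integrand is $O(\tau'^{-3/4})$ as $\tau'\to0$, so $H$
is finite. For $|z|>\rho$ we have $\Phi_z=v$ and
$\Phi_\tau=(\lambda+\av P)_z$. In particular
$\Phi(\pm\rho)^2\le C\sqrt{HQ}$. Since $\dot\rho\ge0$, the motion of the
end points can only decrease $H$. Therefore
\begin{align*}
\dot H&\le-\int_{|z|>\rho}v(\lambda+\av P)
+\sum_\pm\big|\Phi\,(\lambda+\av P)\big|(\pm\rho)\\
&\le-\frac13Q+CD+C(HQ)^{1/4}\sqrt{\rho(D+\rho J^2)}+o(1/\tau),
\end{align*}
where we used Lemma \ref{static}(iii), (v) and \eqref{P}. For any
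$\delta>0$, Young's inequality bounds the third term by
\[
\delta Q+\delta\tau(D+\rho J^2)+C_\delta\,\rho^2\tau^{-2}H .
\]
We add $\kappa\frac{\rm d}{{\rm d}\tau}(\tau\EE)$, estimated by \eqref{dE}
and \eqref{two}. We choose first $\kappa$ small, then $\delta$ small, and
recall that $\rho^2=o(\tau)$. For $\tau\ge\tau_1$, with $\tau_1$ large, we
obtain
\[
\frac{\rm d}{{\rm d}\tau}(H+\kappa\tau\EE)+c\,(Q+\tau D)
\le C\frac{\rho^2}{\tau^2}H+\mathsf e .
\]
We integrate this and use the lower bound in \eqref{two}. The result is
\begin{equation}\label{key}
H(\tau)+c\int_{\tau_1}^\tau(Q+\tau'D)
\le C+C\int_{\tau_1}^\tau\frac{\rho^2}{\tau'^2}H+N(\tau),
\end{equation}
with the nondecreasing function
$N(\tau)=\int_{\tau_1}^\infty\min\{1,\tau/\tau'\}\,
\mathsf e(\tau')\,{\rm d}\tau'$.
Near the zeros we have $u=m$. Hence \eqref{move} and the Cauchy-Schwarz
inequality give
\begin{equation}\label{R}
R(\tau)\le C+C\Big(\log\tau\int_{\tau_1}^\tau\tau'D\Big)^{1/2}.
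\end{equation}

\medskip\noindent{\bf Step 3: bootstrap.}
Since $J\le C/\tau$ and $\rho=o(\sqrt\tau)$, we have $N\le C\sqrt\tau$ and
$\rho^2/\tau^2=o(1/\tau)$. By Gronwall's lemma the left side of
\eqref{key} is at most $C\sqrt\tau$. Then \eqref{R} and \eqref{rho} give
$\rho\le C\tau^{1/3}$.

With this information $\rho^2/\tau^2$ and $J$ are integrable, and so is
$\tau J^2\le CJ$. The ratio $\min\{1,\tau/\tau'\}\rho(\tau')/\rho(\tau)$ is
at most $1$, and it tends to zero as $\tau\to\infty$ for fixed $\tau'$. By
dominated convergence, $N=o(\rho)+o(\log\tau)=o(\rho)$. A second use of
Gronwall's lemma shows that the left side of \eqref{key} is $o(\rho)$. By
\eqref{R},
\begin{equation}\label{Rsmall}
R=o\big(\sqrt{\rho\log\tau}\,\big)=o(\rho).
\end{equation}
Thus $4R\le C+\rho/2$. Since
$\rho(\tau')\min\{1,\sqrt{\tau/\tau'}\}\le\rho(\tau)$, the definition
\eqref{rho} gives $\rho\le C\log\tau+\rho/2$. We conclude that
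\begin{equation}\label{final}
\rho+H+\int_{\tau_1}^\tau(Q+\tau'D)\le C\log\tau ,
\end{equation}
and \eqref{Rsmall} becomes $R=o(\log\tau)$. \qed

\subsection{Proof of Theorem \ref{front}}
By \eqref{final} and Lemma \ref{static}(v), for large $\tau$ the interval
$[\tau/2,\tau]$ contains a time at which
\begin{equation}\label{good}
\|g\|^2+D\le C\tau^{-1}\log\tau .
\end{equation}
Suppose that $k\ge3$, and consider such a time. The function
$W(M)-\frac12M'^2$ vanishes at infinity and has derivative $gM'$. So it is
bounded by $C\|g\|$. At the point $c_1$ of Lemma \ref{static} this gives
$|1-M(c_1)|\le C\|g\|^{1/2}$. On $[z_1,c_1]$ it gives
$|M'|\le C(|1-M|+\|g\|^{1/2})$. By Gronwall's lemma,
\[
1=|1-M(z_1)|\le C\|g\|^{1/2}e^{C(c_1-z_1)} .
\]
Hence $z_2-z_1\ge c\log\tau$, which contradicts Theorem \ref{disp}.
Therefore $k=1$.

At the times \eqref{good}, Lemma \ref{static}(i), (ii) and \eqref{heat} give
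\[
\FF(m)\le\FF(u)+\|\lambda\|\,\|\hat a\|+C\|\hat a\|_{H^1}^2
\le\sigma+C\tau^{-1/2}.
\]
Since $\FF(m)$ is nonincreasing, this bound holds at all times. The bound
$\FF(m)\ge\sigma$ follows from $\frac12m_z^2+W(m)\ge b(m)m_z$. By
\eqref{dD} we also have $D(m)\le C\tau^{-1/2}$.

Now apply Lemma \ref{static}(i) and \eqref{bog} to $m$ itself. The function
$p=\av m'-b(\av m)$ satisfies $\|p\|^2\le C\tau^{-1/2}$. The difference
$w=\av m-\bar m(\cdot-z_1)$ solves
\[
w'=-\frac{\av m+\bar m(\cdot-z_1)}{\sqrt2}\,w+p,\qquad w(z_1)=0 ,
\]
and $\av m$ has the sign of $z-z_1$. Hence $\|w\|_{H^1}\le C\|p\|$, and
\begin{equation}\label{H1}
\|m-\bar m(z-z_1)\|_{H^1}\le C\tau^{-1/4}.
\end{equation}
In particular $Q\to0$ algebraically, so $\Phi(\pm\rho)\to0$ by
\eqref{final}. Conservation of mass reads
\[
\int_{-\rho}^\rho(\av m-\sgn z)
=-2z_*-\int_{|z|>\rho}a+\Phi(\rho)-\Phi(-\rho).
\]
The right side tends to $-2z_*$. By \eqref{H1} and $\rho\le C\log\tau$, the
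left side is $-2z_1+o(1)$. So $z_1\to z_*$. \qed

\section{The initial layer}

We may enlarge $\Psi$, keeping it bounded, nonincreasing and integrable,
so that
\begin{equation}\label{temp}
\Psi(0)\ge1,\qquad\Psi(r')\le\Psi(r)(1+|r-r'|)^2 .
\end{equation}
Indeed, it suffices to take $\sup_{r'}\Psi(r')(1+|r-r'|)^{-2}$, after
raising $\Psi$ to at least $1$ on $[0,1]$. Let $\KK$ be the set of pairs
$(\LL,U)$, where $\LL\in\mathfrak L$ and $U(y,z)$ is $\LL$-periodic in $y$
with $|U-\sgn z|\le\Psi(|z|)$. With the weak$^*$ topology for $U$, this is
a compact metrizable space. Let $m_U$ solve \eqref{ch} with datum $U$.

\begin{thm}\label{unif}
There is $A$ such that $|m_U|\le A$ for all $(\LL,U)\in\KK$ and all
$\tau\ge0$. Moreover $\mathsf F(\tau):=\sup_\KK\FF(m_U(\tau))$ decreases to
$\sigma$ as $\tau\to\infty$.
\end{thm}

\begin{proof}
The solutions are uniformly bounded on a common short time interval. By
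Lemma \ref{trunc}(b) their energies are uniformly bounded at a fixed time
inside this interval, and hence afterwards. Appendix A.1 then gives the
bound $A$. So all $m_U$ solve the same truncated equation \eqref{duh}. By
Lemma \ref{trunc}(a), (b) and dominated convergence, $\FF(m_U(\tau))$ is
continuous on $\KK$ for each $\tau>0$. It decreases to $\sigma$ by Theorem
\ref{front}. By Dini's theorem the convergence is uniform.
\end{proof}

\subsection{Proof of Theorem \ref{gen}}
Choose $\tau_\eta\ge2$ with $\mathsf F(\tau_\eta-1)\le\sigma+\eta$, and fix
$\tau\ge\tau_\eta$. In this proof constants may depend on $\tau$, and
$o(1)$ refers to $\e\to0$. The function $u(x,\tau')=m^\e(\e x,\e^3\tau')$
solves
\[
\partial_{\tau'}u=\Delta\mu(u)+\gamma,\qquad
\gamma(x)=\e^3(G_1-\Delta G_2)(\e x),
\]
on the torus $\Om/\e$. Integrals and norms on this torus are taken with the
measure $\e^{n-1}{\rm d}x$. With $e(u)=\frac12|\nabla u|^2+W(u)$ we then
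have $\FF_\e(m^\e)=\int e(u)$. We write $d$ for the signed distance to
$\G_0/\e$ and $\chi=\sgn d$.

Let $u_1$ and $u_2$ solve the truncated equation \eqref{duh}, at the level
$A$ of Theorem \ref{unif}, with data $m_*^\e(\e\,\cdot)$ and
$m_0^\e(\e\,\cdot)$ respectively.

\medskip\noindent{\bf Step 1: the truncated solutions.}
We claim that for each $\tau'\in(0,\tau]$ and $i=1,2$
\begin{equation}\label{claim}
\limsup_{\e\to0}\int e(u_i(\tau'))\le\mathsf F(\tau')|\G_0|,\qquad
\|(f-f_A)(u_i(\tau'))\|\to0 .
\end{equation}
By A1(a) and Lemma \ref{trunc}(c), $\|u_2-u_1\|_{H^1}\to0$ at time $\tau'$.
Both functions are uniformly bounded, so it suffices to treat $u_1$.

Let $F^\e$ be either $e(u_1)$ or $(f-f_A)(u_1)^2$. By Lemma \ref{trunc}(b),
$F^\e\le C(\Psi(|d|)^2+\e^6)$. So the contribution of $\{|d|\ge L-1\}$ to
$\int F^\e$ is arbitrarily small for $L$ large and $\e$ small. For
$\xi\in\G_0$ let $C_L(\xi)$ be the cylinder centered at the origin, with
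axis $\nu(\xi)$, radius $L$ and height $2L$, and let $\omega_L$ be the area
of its base. If $|d(x)|<L-1$, the set of $\xi\in\G_0$ with
$x-\xi/\e\in C_L(\xi)$ has area at least $(1-o(1))\e^{n-1}\omega_L$,
uniformly in $x$. By Fubini's theorem,
\[
\int_{|d|<L-1}F^\e\le(1+o(1))\int_{\G_0}\Big(\frac1{\omega_L}
\int_{C_L(\xi)}F^\e(\xi/\e+x)\,{\rm d}x\Big){\rm d}S_\xi .
\]
For almost every $\xi$, by A1 and Lemma \ref{trunc}(a), every subsequence
of $u_1(\xi/\e+\cdot,\tau')$ has a further subsequence which converges in
$C^1_{\rm loc}$, up to an orthogonal change of coordinates, to some
$m_U(\tau')$ with $(\LL,U)\in\KK$. The $\limsup$ of the bracket is therefore
at most $(1+C/L)\mathsf F(\tau')$ in the first case. In the second case it
is zero, since $|m_U|\le A$. The bracket is uniformly bounded. Fatou's
lemma, followed by $L\to\infty$, proves \eqref{claim}.

\medskip\noindent{\bf Step 2: removal of the truncation.}
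Put $h=(f-f_A)(u_2)$. By \eqref{claim} and dominated convergence,
$\int_0^\tau\|h\|^2\to0$. The difference $w=u-u_2$ has mean zero, vanishes
initially, and solves
\[
\partial_{\tau'}w=\Delta\big(-\Delta w+f(u_2+w)-f(u_2)+h\big).
\]
Let $\|w\|_{-1}=\|\nabla\Delta^{-1}w\|$. We use
$(f(u_2+w)-f(u_2))w\ge\frac14w^4-w^2$ and
$\|w\|^2\le\|w\|_{-1}\|\nabla w\|$ to get
\[
\frac12\frac{\rm d}{{\rm d}\tau'}\|w\|_{-1}^2+\frac12\|\nabla w\|^2
+\frac14\int w^4\le2\|w\|_{-1}^2+\|h\|^2 .
\]
Consequently
\[
\|w(\tau)\|_{-1}^2+\int_0^\tau\!\!\int\big(|\nabla w|^2+w^2+w^4\big)\to0 .
\]
Since $u_2$ is bounded,
\[
e(u)\le e(u_2)+C\sqrt{e(u_2)}\,(|w|+|\nabla w|)
+C(|\nabla w|^2+w^2+w^4).
\]
With \eqref{claim} and Fatou's lemma this gives
\[
\limsup_{\e\to0}\int_{\tau-1}^\tau\!\int e(u)\le(\sigma+\eta)|\G_0| .
\]
The energy is almost decreasing:
\begin{equation}\label{almost}
\frac{\rm d}{{\rm d}\tau'}\int e(u)
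\le\int\big(f(u)\gamma-u\Delta\gamma\big)
\le C\e^2\Big(1+\int e(u)\Big).
\end{equation}
This proves the first assertion. It also bounds $\|\nabla w(\tau)\|$, so
$\|w(\tau)\|\to0$. Finally $\|u_2-\chi\|\le C$ by Lemma \ref{trunc}(b), (c).
In the original variables, $\|u(\tau)-\chi\|\le C$ is the second
assertion. \qed

\section{Proof of Theorem \ref{limit}}

Theorem \ref{limit} is a consequence of Theorem \ref{gen} and of the next
result. Its proof uses the relative energy of Fischer, Laux and Simon
\cite{FLS}. It also uses the idea, due to Fischer, Hensel, Laux and Simon
\cite{FHLS}, of reducing to a graph at the times of moderate dissipation.

\begin{thm}\label{prop}
Let $\G_t$ be a smooth solution of \eqref{ms} on $[0,T]$. Let $m^\e$ solve
\eqref{gch} with smooth data such that $m^\e(0)\to\bar\chi(0)$ in $L^1$ and
$\limsup\FF_\e(m^\e(0))\le\sigma|\G_0|$. Then \eqref{conv} holds with
$t_\e=0$.
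\end{thm}

\begin{proof}
{\bf Step 1: the relative energy.} Let $d=d(\cdot,\G_t)$. We choose three
smooth fields on $\Om\times[0,T]$.
\begin{itemize}
\item $\nn=\eta(d)\nabla d$, where $\eta$ has small support,
$\eta(r)=1-r^2$ near $0$, and $0\le\eta(r)\le1-c\min\{r^2,1\}$.
\item $\vartheta$ is a nondecreasing function of $d$, equal to $d$ near
$\G_t$ and locally constant outside a thin tube.
\item $B=-V\nu$ on $\G_t$, and $\dv B=0$ near $\G_t$. Such a field is found
by setting $B=b\nabla d$, solving $\nabla d\cdot\nabla b+b\Delta d=0$ along
the normals, and cutting off.
\end{itemize}
The function $\phi=\vartheta-\frac\sigma2\dv\nn$ equals $\bar\mu+G_2$ on
$\G_t$. Define
\[
\EE_\e(t)=\FF_\e(m^\e)-\int\phi\,m^\e+\int\vartheta\bar\chi .
\]
By assumption, $\limsup\EE_\e(0)\le0$. Let $\delta>0$ be small, and let
$T_\e\le T$ be maximal such that $\EE_\e\le\delta$ on $[0,T_\e]$. On this
interval $\FF_\e(m^\e)\le C$.

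Let $e_\e$ be the energy density, $\nu_\e=\nabla m^\e/|\nabla m^\e|$, and
$\psi^\e=\int_0^{m^\e}\sqrt{2W}$. The functions $\psi^\e-\frac\sigma2m^\e$
and $(|m^\e|-1)_+$ are $O(\sqrt\e)$ in $L^1$. Hence
\begin{equation}\label{coer}
\EE_\e=\int(e_\e-|\nabla\psi^\e|)+\int(1-\nu_\e\cdot\nn)|\nabla\psi^\e|
+\int|\vartheta||m^\e-\bar\chi|+o(1),
\end{equation}
and the three integrands are nonnegative. In particular
$\|m^\e-\bar\chi\|_{L^1}^2\le C\EE_\e+o(1)$. So it suffices to prove that
$T_\e=T$ for small $\e$ and that $\sup\EE_\e\to0$.

\medskip\noindent{\bf Step 2: its evolution.} Put $w^\e=\mu^\e+G_2$ and
$\mathsf T_\e=e_\e I-\e\nabla m^\e\otimes\nabla m^\e$. For every smooth
vector field $X$,
\begin{equation}\label{var}
\int\mathsf T_\e:\nabla X=\int m^\e\dv(w^\e X).
\end{equation}
Choose $X$ with $\int\bar\chi\dv X=1$. For small $\delta$, \eqref{var}
bounds the mean of $w^\e$ and gives
$\|\mu^\e\|_{H^1}\le C(1+\|\nabla\mu^\e\|)$. Define
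\[
\Lambda_{\mu,m}(\varphi)=-\int\nabla\varphi\cdot\nabla\mu+\int\varphi G_1
-\int m\dv(\varphi B).
\]
Since $\partial_t\bar\chi=-B\cdot\nabla\bar\chi$, we have
$\Lambda_{\bar\mu,\bar\chi}=0$. We differentiate $\EE_\e$ and use
\eqref{var} with $X=B$. This gives
$\dot\EE_\e=\Lambda_{\mu^\e,m^\e}(w^\e-\phi)+I_\e$, where
\[
I_\e=\int\mathsf T_\e:\nabla B
+\frac\sigma2\int m^\e\dv(\partial_t\nn+B\dv\nn)
+\int(\bar\chi-m^\e)\big(\partial_t\vartheta+\dv(\vartheta B)\big).
\]
Clearly
\begin{equation}\label{crude}
\Lambda_{\mu^\e,m^\e}(w^\e-\phi)
\le-\|\nabla\mu^\e\|^2+C(1+\|\nabla\mu^\e\|),\qquad|I_\e|\le C .
\end{equation}
Thus $\dot\EE_\e\le C$ and $\int_0^{T_\e}\|\mu^\e\|_{H^1}^2\le C$. The
constants do not depend on the small number $\delta$.

We now estimate $I_\e$ more precisely. The last integrand is bounded by
$C|\vartheta||m^\e-\bar\chi|$. Let $\mathsf A_{ij}=\partial_jB_i$. The flow
of $B$ transports $\G_t$, so the field
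\[
Y=\partial_t\nn+(B\cdot\nabla)\nn+\mathsf A^T\nn-(\nn\cdot\mathsf A\nn)\nn
\]
vanishes on $\G_t$. Moreover $\nn\cdot Y=O(d^2)$, since $|\nn|=\eta(d)$ and
$\partial_td+B\cdot\nabla d=O(d)$. In the first two terms of $I_\e$ we
replace $\mathsf T_\e$ by $(I-\nu_\e\otimes\nu_\e)|\nabla\psi^\e|$ and
$\frac\sigma2m^\e$ by $\psi^\e$. The error is at most
$C(\int e_\e-|\nabla\psi^\e|)^{1/2}+o(1)$. We then use the identity
\[
\dv(B\dv\nn)=\dv\big(\nn\dv B+(B\cdot\nabla)\nn-\mathsf A\nn\big)
\]
and integrate by parts. The two terms become
\[
\int\Big[(\dv B+\nn\cdot\mathsf A\nn)(1-\nu_\e\cdot\nn)
-(\nu_\e-\nn)\cdot\mathsf A(\nu_\e-\nn)-\nu_\e\cdot Y\Big]|\nabla\psi^\e| .
\]
The bracket is at most $C(1-\nu_\e\cdot\nn)$, because this quantity
controls $|\nu_\e-\nn|^2+\min\{d^2,1\}$. By Theorem \ref{ton}, for each $L$
the integral of $e_\e-|\nabla\psi^\e|$ tends to zero uniformly over the
times at which $\|\nabla\mu^\e\|\le L$. The other times have measure at
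most $C/L^2$. Therefore
\begin{equation}\label{I}
\int_0^tI_\e\le C\int_0^t\EE_\e+o(1),\qquad t\le T_\e .
\end{equation}

\medskip\noindent{\bf Step 3: passage to the limit.} The functions
$\psi^\e$ are bounded in $BV(\Om)$, and $\partial_tm^\e$ is bounded in
$L^2(H^{-1})$. We pass to a subsequence along which $T_\e\to T_*>0$ and, on
compact subintervals of $[0,T_*)$,
\[
m^\e\to\chi\ \text{ in }C(L^2),\qquad
\mu^\e\rightharpoonup\mu\ \text{ in }L^2(H^1),\qquad
\EE_\e\to\EE\ \text{ pointwise}.
\]
The last convergence follows from Helly's theorem. We have $|\chi|=1$,
$\partial_t\chi=\Delta\mu+G_1$ and $0\le\EE\le\delta$. Put $w=\mu+G_2$,
$D=\|\nabla\mu\|^2$ and $D_*=\liminf\|\nabla\mu^\e\|^2$. We use Fatou's
lemma on $\{D_*>D\}$ and weak lower semicontinuity on the complement. With
\eqref{I} we get
\begin{equation}\label{lim}
\EE(t)\le\int_0^t\Big(C\EE+\Lambda_{\mu,\chi}(w-\phi)-(D_*-D)_+\Big).
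\end{equation}
By \eqref{var}, $|\int\chi\dv(wX)|\le C$ for almost every $t$. So the first
bound in \eqref{crude} also holds in the limit. Hence there is $D_0$,
independent of $\delta$, such that
$\Lambda_{\mu,\chi}(w-\phi)-(D_*-D)_+\le0$ whenever $D_*>D_0$.

\medskip\noindent{\bf Step 4: the times with $D_*\le D_0$.} We now fix
$\delta$ so small that Lemma \ref{graph} applies. At such a time $\chi$ has
as its interface a normal graph $\G^h$ over $\G_t$, with $h$ small in
$C^1$. By \eqref{coer} and lower semicontinuity,
$\|h\|_{H^1(\G_t)}^2\le C\EE$. We may assume that $\chi$ is differentiable
at $t$ as a curve in $H^{-1}$, with derivative $\Delta\mu+G_1$.

If $\varphi\in H^1$ and $\varphi\chi(t)\ge0$, then
$t'\mapsto\int\varphi\chi(t')$ is maximal at $t$. So $\Delta\mu+G_1$
annihilates $\varphi$. A Lipschitz function vanishing on $\G^h$ is a
difference of two such functions. It follows that
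\begin{equation}\label{ann}
\Lambda_{\mu,\chi}(\varphi)=0\quad
\text{for every Lipschitz $\varphi$ vanishing on }\G^h .
\end{equation}

Extend $h$ constantly along the normals, and let
$\Theta(\xi)=\xi-h\,\eta_1(d)\nabla d$, where $\eta_1$ is a fixed cutoff
equal to $1$ near $0$. This is a diffeomorphism, $C^1$ close to the
identity, with $\chi=\bar\chi\circ\Theta$ and
$\|\Theta-{\rm id}\|_{H^1}\le C\|h\|_{H^1}$. Put
$\tilde\mu=\bar\mu\circ\Theta$. We change variables in
$\Lambda_{\bar\mu,\bar\chi}(\varphi\circ\Theta^{-1})=0$ and use that
$\nabla\bar\mu$ is bounded. This gives
$|\Lambda_{\tilde\mu,\chi}(\varphi)|\le C\|h\|_{H^1}\|\varphi\|_{H^1}$.
Moreover $\Lambda_{\tilde\mu,\chi}(1)=-\int(\chi-\bar\chi)\dv B=0$. Thus
\begin{equation}\label{tilde}
|\Lambda_{\tilde\mu,\chi}(\varphi)|\le C\|h\|_{H^1}\|\nabla\varphi\| .
\end{equation}
The function $(\bar\mu+G_2-\phi)\circ\Theta$ vanishes on $\G^h$.
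Subtracting it from $w-\phi$ leaves $\mu-\tilde\mu+\varrho$, where
\[
\varrho=(G_2-\phi)-(G_2-\phi)\circ\Theta,\qquad
\|\varrho\|_{H^1}\le C\|h\|_{H^1}.
\]
By \eqref{ann}, \eqref{tilde} and Young's inequality,
\[
\Lambda_{\mu,\chi}(w-\phi)
=-\int\nabla(\mu-\tilde\mu+\varrho)\cdot\nabla(\mu-\tilde\mu)
+\Lambda_{\tilde\mu,\chi}(\mu-\tilde\mu+\varrho)
\le C\|h\|_{H^1}^2\le C\EE .
\]

Now \eqref{lim} and Gronwall's lemma give $\EE=0$ on $[0,T_*)$. Since
$\dot\EE_\e\le C$, it follows that $\sup_{[0,T_\e]}\EE_\e\to0$. Hence
$T_\e=T$ for small $\e$. The subsequence was arbitrary, so the theorem is
proved.
\end{proof}

To prove Theorem \ref{limit}, we use Theorem \ref{gen} and a diagonal
argument to choose $\tau_\e\to\infty$ so slowly that
$t'_\e=\e^3\tau_\e\le t_\e$, that $t'_\e\to0$, and that $m^\e(t'_\e)$
satisfies the hypotheses of Theorem \ref{prop}. We apply that theorem to
$m^\e(t'_\e+\cdot)$. Since $\bar\chi(t)\in L^2$ and $|\G_t|$ are uniformly
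continuous in $t$, \eqref{conv} follows. \qed

\section{Appendix}

\subsection*{A.1: Bounded solutions}
The kernel $k_\tau$ of $S_\tau=e^{-\tau\Delta^2}$ on $\R^n$ satisfies
\[
|\nabla^lk_\tau(x)|\le C\tau^{-(n+l)/4}e^{-c|x|\tau^{-1/4}} .
\]
Given $A\ge2$, let $f_A$ be smooth, bounded together with its derivatives,
and equal to $f$ on $[-A,A]$. For bounded $u_0$ and $\gamma$ the equation
\begin{equation}\label{duh}
u(\tau)=S_\tau u_0+\int_0^\tau S_{\tau-\tau'}
\big(\Delta f_A(u)+\gamma\big)\,{\rm d}\tau'
\end{equation}
has a unique solution which is bounded on bounded time intervals.

\begin{lem}\label{trunc}
On every bounded time interval the following hold.
\begin{itemize}
\item[(a)] If the data converge weakly$^*$ in $L^\infty$ and $\gamma\to0$
uniformly, then for $\tau>0$ the solutions converge in $C^1_{\rm loc}$ to
the solution with the limit datum and $\gamma=0$.
\item[(b)] Let $d$ be a signed distance and let $\Psi$ satisfy
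\eqref{temp}. If $|u_0-\sgn d|\le\Psi(|d|)$, then
\[
|u-\sgn d|+\tau^{1/4}|\nabla u|\le C\big(\Psi(|d|)+\|\gamma\|_\infty\big).
\]
\item[(c)] On a torus, two solutions with the same $\gamma$ satisfy
\[
\|u-\tilde u\|+\tau^{1/4}\|\nabla(u-\tilde u)\|\le C\|u_0-\tilde u_0\|,
\]
with $C$ independent of the size of the torus.
\end{itemize}
\end{lem}

\begin{proof}
For (a) we use the supremum norm with weight $(1+|x|)^{-1}$, for (b) the
supremum norm with weight $(\Psi(|d|)+\|\gamma\|_\infty)^{-1}$, and for (c)
the $L^2$ norm. In each of them $\nabla^lS_\tau$ has norm at most
$C\tau^{-l/4}$. We iterate \eqref{duh}, in which the kernel
$(\tau-\tau')^{-1/2}$ appears. One further use of \eqref{duh}, with the
kernel $(\tau-\tau')^{-3/4}$, estimates the gradient.

In (a), the free term of the equation for the difference is bounded and
tends to zero for each $\tau>0$, so dominated convergence applies. In (b)
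we use $|f_A(u)|\le C|u-\sgn d|$ and
\[
|S_\tau\sgn d-\sgn d|+\tau^{1/4}|\nabla S_\tau\sgn d|\le C\Psi(|d|).
\]
The latter holds because $\sgn d$ is constant on the ball of radius
$|d(x)|$ about $x$.
\end{proof}

With $f$ in place of $f_A$, the same iteration gives a unique bounded
solution on a time interval which depends only on the supremum norms of the
data. It is smooth for $\tau>0$. On $Z$ we apply the iteration to
$m-\bar m$ in $L^2\cap L^\infty$, and we obtain
$\|\nabla^l(m-\bar m)\|\le C\tau^{-l/4}$ for small $\tau$.

For $n\le3$, a bound on the energy controls $m$ in $L^6$, and so $f(m)$ in
$L^2$, uniformly on unit balls. The operator $\Delta S_\tau$ maps such
functions to $L^\infty$ with norm $C\tau^{-1/2-n/8}$ for $\tau\le1$, and
this is integrable. Hence an energy bound gives a bound in $L^\infty$, and
then on all derivatives. The energy decreases on $Z$, and on the torus it
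obeys \eqref{almost}. So the solutions are global.

\subsection*{A.2: Interfaces with bounded chemical potential}
We use the following theorem of Tonegawa \cite{To}, in the notation of
Section 5. See also \cite{RT}.

\begin{thm}\label{ton}
Let $n/2<p<n$. Suppose that $\FF_\e(m^\e)$, $\|m^\e\|_\infty$ and the
$W^{1,p}$ norm of $w^\e=-\e\Delta m^\e+f(m^\e)/\e$ are bounded as $\e\to0$.
Then $e_\e-|\nabla\psi^\e|\to0$ in $L^1$. Along a subsequence,
$\sigma^{-1}e_\e\,{\rm d}\xi$ converges to the weight of an integral
$(n-1)$-varifold. Its mean curvature is bounded in $L^q$,
$q=p(n-1)/(n-p)>n-1$, in terms of the above bounds.
\end{thm}

For $n=2,3$ the theorem applies as soon as $\FF_\e(m^\e)$ and
$\|w^\e\|_{H^1}$ are bounded. Indeed, we may take $p=3/2$ if $n=2$ and
$p=2$ if $n=3$. Moreover $v=(|m^\e|-2)_+$ satisfies
$-\e^2\Delta v+v\le\e|w^\e|$, so that
$\|v\|_\infty\le C\e^{1-n/6}\|w^\e\|_{L^6}$.

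\begin{lem}\label{graph}
Given $D_0$ and $\kappa>0$, there is $\delta>0$ with the following
property. If $D_*(t)\le D_0$ and $\EE(t)\le\delta$, then $\chi(t)=\pm1$ on
the two sides of a normal graph $\G^h$ over $\G_t$, with
$\|h\|_{C^1}\le\kappa$.
\end{lem}

\begin{proof}
Apply Theorem \ref{ton} along a subsequence which realizes $D_*(t)$. The
weight of the limit varifold is at least $\frac12|\nabla\chi(t)|$. Its mass
is at most $|\G_t|+C\sqrt\delta$, and its mean curvature is bounded in
$L^q$ in terms of $D_0$. Also
$\|\chi(t)-\bar\chi(t)\|_{L^1}\le C\sqrt\delta$.

Consider any sequence of such varifolds with $\delta\to0$ and with times
converging to some $t$. By lower semicontinuity of the perimeter and the
bound on the mass, their weights converge to the area measure of $\G_t$
with multiplicity one. Since $q>n-1$, the monotonicity formula gives
Hausdorff convergence of the supports. Allard's regularity theorem
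\cite{Al} then shows that the supports are normal graphs converging to
$\G_t$ in $C^1$. The function $\chi$ is locally constant off the support
and close to $\bar\chi$ in $L^1$. This proves the lemma.
\end{proof}

\end{document}
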